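\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Der}{{\mathcal D}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Inequivalent complete norms]{Inequivalent complete norms and
discontinuous derivations on an integral domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We ask whether a commutative Banach algebra without zero divisors must have
a unique complete norm, and whether its derivations must be continuous.
Assuming the continuum hypothesis, we show that both answers are negative.
There is a separable Banach algebra which is an integral domain, and which has
discontinuous derivations, discontinuous automorphisms, and
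$2^{\mathfrak c}$ pairwise inequivalent complete algebra norms. Thus the
theorems of Johnson and of Johnson and Sinclair cannot be extended, within
ZFC, from semisimple to semiprime Banach algebras. The algebra itself is
built without the continuum hypothesis. Its radical is topologically simple,
and has infinitely many independent bounded derivations.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex Banach algebra. A basic question of the subject is how
much of the norm of $A$ is determined by its multiplication. When $A$ is
semisimple the answer is given by the following results of Johnson
\cite{johnson} and of Johnson and Sinclair \cite{johnson-sinclair}.

\begin{thm}
\label{semisimple}
Let $A$ be a semisimple Banach algebra. Then
\begin{enumerate}
\item all complete algebra norms on $A$ are equivalent, and
\item every derivation of $A$ is continuous.
\end{enumerate}
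\end{thm}

At the other extreme are the radical algebras, in which every element is
quasi-nilpotent. Even there the norm is far from arbitrary. Esterle
\cite{esterle} proved that if $\sigma(T)=\{1\}$ and $T\ne I$, then
$\liminf_n n\|T^{n+1}-T^n\|\ge 1/96$. Kalton, Montgomery-Smith, Oleszkiewicz
and Tomilov \cite{kmot} found the sharp constant $1/e$, together with a general
method for obtaining such estimates. Esterle's inequality arose in a study of
the closed ideal problem, and that problem is closely tied to the question of
whether Theorem~\ref{semisimple} survives in the presence of a radical.

Something has to be assumed, since every linear map is a derivation for the
zero product. The natural hypothesis is that $A$ is semiprime, that is, it has
no nonzero nilpotent ideal. This leads to three long-standing questions; see
Cusack \cite{cusack}, Runde \cite{runde}, and \cite[Chapter 5]{dales}.
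\begin{enumerate}
\item[(Q1)] Are all complete algebra norms on a semiprime Banach algebra
equivalent?
\item[(Q2)] Is every derivation of a semiprime Banach algebra continuous?
\item[(Q3)] Is the separating ideal of a derivation of a Banach algebra, or of
an epimorphism between Banach algebras, always nilpotent?
\end{enumerate}
Here the separating ideal of $\theta$ is the set of all limits of sequences
$(\theta x_n)$ with $x_n\to0$. It is a closed ideal, which is zero exactly
when $\theta$ is continuous.

As far as we know, these questions have remained open even for commutative
integral domains. The answers are positive for Banach algebras of power series
\cite{loy}, and under various conditions on the radical or on the prime ideals
\cite{garimella1}, \cite{garimella2}, \cite{runde}. Thomas \cite{thomas}
proved that every derivation of a commutative Banach algebra maps into the
radical, as it would if it were continuous. Cusack \cite{cusack} explained why
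a counterexample is hard to find: it would produce a topologically simple
radical Banach algebra. In the commutative case the existence of such an
algebra is the closed ideal problem (see \cite{esterle}, \cite{read2}).

In this paper we show that, under the continuum hypothesis, all three
questions have negative answers, and that a single separable commutative
integral domain serves for all of them (Theorem~\ref{derivation} and
Corollaries~\ref{norms} and~\ref{questions}). Consequently none of them can be
answered positively in ZFC. Our algebra has $2^{\mathfrak c}$ pairwise
inequivalent complete norms. These norms are equivalent on every finitely
generated subalgebra, so they cannot be told apart by the growth of $\|T^n\|$
or the decay of $\|T^{n+1}-T^n\|$ for any element $T$. We do not know whether
the continuum hypothesis can be removed. Recall that it also appears in the
discontinuous homomorphisms of $C(K)$ found by Dales \cite{dales-hom} and
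Esterle \cite{esterle-hom}, and that there some axiom beyond ZFC is necessary
\cite{dales-woodin}.

The proof has two parts. In Section~\ref{many} we construct a topologically
simple commutative algebra with many bounded derivations. In
Sections~\ref{derivations} and~\ref{uniqueness} we prove a partial converse to
Cusack's theorem: every separable algebra of this kind has discontinuous
derivations and discontinuous automorphisms. For automorphisms we have to solve
a nonlinear problem with large data. What makes this possible is the principle
exploited in \cite{kmot}, that an inversion which is valid near the origin is
valid for quasi-nilpotent elements of any norm.

Let us record where the other ideas come from. Imposing approximate
divisibility in stages goes back to the operators without invariant subspaces
of Enflo \cite{enflo} and Read \cite{read1}. Our construction is closer in
spirit to two recent examples on Hilbert space. The first is the operator
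without hyperinvariant subspaces in \cite{openai}, which is assembled from
fibers whose invariant subspaces are totally ordered. The second is the operator
without invariant subspaces due to Claude (Anthropic), which is obtained by
coupling finite-dimensional blocks; we know it through the accounts in
\cite{quasidiagonal}, \cite{factors}, \cite{convex}. No result of these papers
is used here. The use of the Mittag-Leffler theorem to build discontinuous
homomorphisms comes from Allan \cite{allan} and Esterle \cite{esterle-ml}.
Patching together automorphisms along $\omega_1$ is familiar from the work of
Phillips and Weaver on the Calkin algebra \cite{phillips-weaver}, and
Lemma~\ref{G admissible} uses the path method of Moser \cite{moser}.

All algebras and linear maps below are complex. We write $R^\#$ for the
unitization of $R$, with norm $\|\lambda+a\|=|\lambda|+\|a\|$. The cardinality
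of the continuum is $\mathfrak c$, and CH stands for the hypothesis
$\mathfrak c=\aleph_1$.

\section{An Algebra with Many Derivations}
\label{many}

This section is devoted to the following result, which does not require CH.

\begin{thm}
\label{algebra}
There exists a separable commutative Banach algebra $R$ such that
\begin{enumerate}
\item $aR$ is dense in $R$ for every nonzero $a\in R$, and
\item for every finite set $F\subset R$ there is a nonzero bounded derivation
of $R$ that vanishes on $F$.
\end{enumerate}
\end{thm}

Let us note two consequences. First, (1) implies that $R$ has no zero
divisors, for if $ab=0$ and $a\ne0$, then $bR=b\,\overline{aR}=0$, so $b=0$.
Second, $R$ has no characters. Indeed a character would be injective by (1),
and $R=\C$ is excluded by (2). Thus $R$ is radical, $1+a$ is invertible in
$R^\#$ for every $a\in R$, and $R^\#$ is an integral domain.

We will obtain $R$ as a limit of finite-dimensional nilpotent algebras. Let
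$\Sigma$ be a nonempty finite subset of $(0,\infty)$ such that
$$ \alpha,\beta\in\Sigma,\quad \alpha+\beta\le\max\Sigma
   \qquad\Longrightarrow\qquad \alpha+\beta\in\Sigma . $$
Let $\C[\Sigma]$ be the commutative algebra with basis
$(z^\alpha)_{\alpha\in\Sigma}$ and product $z^\alpha z^\beta=z^{\alpha+\beta}$,
where $z^\gamma=0$ for $\gamma>\max\Sigma$. By a {\it monomial algebra} we mean
an algebra together with an identification with some $\C[\Sigma]$.

Every $\Q$-linear map $\phi:\R\to\C$ gives a derivation
$\partial_\phi z^\alpha=\phi(\alpha)z^\alpha$ of $\C[\Sigma]$. We will say that
a derivation is {\it special} if it is a finite sum of derivations
$c\,\partial_\phi$ with $c\in\C[\Sigma]$.

\begin{lemma}
\label{doubling}
Let $A$ be a monomial algebra, and let $n\ge1$. Then there is a
finite-dimensional space $J$, and for each $0<\eta<1$ a product $\circ_\eta$
making $B=A\oplus A\oplus J$ into a monomial algebra $B_\eta$, with the
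following properties.
\begin{enumerate}
\item As $\eta\to0$, the product $\circ_\eta$ converges to the product
$$ (a,b,h)\circ_0(a',b',h')=(aa',bb',0). $$
\item If $f=(a,b,h)$ with $b\ne0$, then $f\circ_\eta B$ contains
$A\oplus0\oplus0$.
\item For every special derivation $D$ of $A$ there are special derivations
$D_\eta$ of $B_\eta$ that converge to $D\oplus D\oplus0$ as $\eta\to0$.
\item Each $B_\eta$ has special derivations $D_1,\dots,D_n$ and elements
$u_1,\dots,u_n$ such that the element $\det(D_iu_j)$ of $B_\eta$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=\C[\Sigma]$. Dilating $\Sigma$ changes neither the algebra nor its
special derivations, so we may assume that $\max\Sigma=1$. Put
$\sigma=\min\Sigma$. Fix $K>\max(2/\sigma,3n)$, and fix numbers
$\omega_1,\dots,\omega_n\in(1,2)$ that are linearly independent over $\Q$. Let
$P$ be the additive semigroup generated by $0$ and by the positive numbers among
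$$ \alpha,\quad \alpha-\beta,\quad \alpha+\beta-1,\quad K\alpha-2,\quad
   \omega_i-1 \qquad(\alpha,\beta\in\Sigma,\ 1\le i\le n). $$
Then $\Sigma\cup(1+P)$ is a subsemigroup of $P$, and
$$ \Sigma'=\bigl(\Sigma\cup(1+P)\bigr)\cap(0,K] $$
is finite. Since $1\in P$, the set $\Sigma'$ contains $K\Sigma$, and it also
contains each $\omega_i$. In particular $\max\Sigma'=K$, and $\C[\Sigma']$ is
defined. Note that $\Sigma'\cap(0,1]=\Sigma$. Thus $\Sigma'$ is the disjoint
union of $K\Sigma$, $\Sigma$, and a set $\Delta\subset(1,K)$.

Let $J$ have the basis $(e_\gamma)_{\gamma\in\Delta}$. Putting
$e_{K\alpha}=(z^\alpha,0,0)$ and $e_\alpha=(0,z^\alpha,0)$ for
$\alpha\in\Sigma$, we obtain a basis $(e_\gamma)_{\gamma\in\Sigma'}$ of $B$.
Define
$$ \psi(\gamma)=\left\{
   \begin{array}{cl}
   0 & \text{if $\gamma\in K\Sigma$,}\\
   \gamma & \text{if $\gamma\in\Sigma$,}\\
   \sigma/\gamma & \text{if $\gamma\in\Delta$,}
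   \end{array}\right. $$
and identify $B_\eta$ with $\C[\Sigma']$ by
$e_\gamma=\eta^{\psi(\gamma)}z^\gamma$. Then
$e_\gamma\circ_\eta e_{\gamma'}=0$ if $\gamma+\gamma'>K$, and otherwise
$$ e_\gamma\circ_\eta e_{\gamma'}=\eta^\kappa e_{\gamma+\gamma'},\qquad
   \kappa=\psi(\gamma)+\psi(\gamma')-\psi(\gamma+\gamma'). $$

If $\gamma+\gamma'\in\Sigma$, then $\gamma,\gamma'\in\Sigma$ and $\kappa=0$. If
$\gamma+\gamma'\in K\Sigma$, then $\kappa\ge0$, with equality exactly when
$\gamma,\gamma'\in K\Sigma$. If $\gamma+\gamma'\in\Delta$, then one of the
summands, say $\gamma$, lies outside $K\Sigma$. Whether $\gamma\in\Sigma$ or
$\gamma\in\Delta$, we have $\psi(\gamma)>\sigma/(\gamma+\gamma')$, and so
$\kappa>0$. This proves (1).

For (2), write $f$ as a combination of the $z^\gamma$. Since $b\ne0$, the least
exponent $\beta$ that occurs belongs to $\Sigma$. Every larger
$\gamma\in\Sigma'$ satisfies $\gamma-\beta\in P$. So in the untruncated
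semigroup algebra of $P$ we have $f=\lambda z^\beta(1-y)$, where
$\lambda\ne0$, and all exponents of $y$ are positive. Given $\alpha\in\Sigma$,
put
$$ g=\lambda^{-1}z^{K\alpha-\beta}(1+y+\dots+y^{N-1}). $$
All exponents of $g$ lie in $1+P$, because
$K\alpha-\beta=1+(K\alpha-2)+(1-\beta)$. Also
$fg=z^{K\alpha}-z^{K\alpha}y^N$. Taking $N$ large and discarding all exponents
greater than $K$, we obtain $fg=z^{K\alpha}$ in $\C[\Sigma']$.

For (3) it is enough to consider $D=c\,\partial_\phi$. Let
$\phi'(\gamma)=\phi(\gamma/K)$, and put
$$ D_\eta f=(c,0,0)\circ_\eta\partial_{\phi'}f
           +(0,c,0)\circ_\eta\partial_\phi f . $$
The operators $\partial_\phi$ and $\partial_{\phi'}$ are diagonal in the basis
$(e_\gamma)$, and do not depend on $\eta$. So (1) shows that
$D_\eta\to D\oplus D\oplus0$.

For (4), choose $\Q$-linear maps $\phi_i$ with $\phi_i(\omega_j)=\delta_{ij}$.
Take $D_i=z^1\partial_{\phi_i}$ and $u_j=z^{\omega_j}$. The determinant is
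$z^{n+\omega_1+\dots+\omega_n}$, which is nonzero since $K>3n$.
\end{proof}

Let us explain how the lemma will be used. We identify $x\in A$ with
$(x,x,0)$, and measure the second copy of $A$ in a much smaller norm than the
first. An element close to a nonzero $q\in A$ then divides $(x,0,0)$, which is
close to $x$. The quotient may be very large. But it need not grow at any later
stage, because in a direct product one can divide in each coordinate
separately.

To make this precise, define a {\it requirement} in a finite-dimensional
algebra to be a list $(q,x,\rho,\epsilon,M)$, where $q,x$ are elements and
$\rho,\epsilon,M>0$. A norm $p$ {\it meets} this requirement if
\begin{equation}
\label{meets}
 \max_{p(f-q)\le\rho}\ \min_{p(g)\le M}\ p(fg-x)<\epsilon .
\end{equation}
By compactness, this just says that for each $f$ with $p(f-q)\le\rho$ there is
a $g$ with $p(g)\le M$ and $p(fg-x)<\epsilon$. Observe that the left side of
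\eqref{meets} depends continuously on the product.

\begin{proof}[Proof of Theorem~\ref{algebra}]
Fix integers $1\le l(n)\le n$ such that every positive integer occurs
infinitely often in the sequence $(l(n))$. We will construct vector spaces
$A_1\subset A_2\subset\cdots$, each with a product $*_n$ that makes it a
monomial algebra. The space $A_n$ will carry norms $p_1\ge p_2\ge\dots\ge p_n$,
each of which is extended to the later spaces under the same name, and a finite
set $\mathcal R_n$ of requirements, increasing with $n$. For each $m<n$ there
will be special derivations $D^n_{m1},\dots,D^n_{mm}$ of $A_n$. There will also
be elements $u_{m1},\dots,u_{mm}\in A_{m+1}$ and a constant $C_m>0$, which do
not depend on $n$. We demand the following for all $k\le n$ and $m<n$.
\begin{enumerate}
\item[(a)] $p_k(f*_ng)\le(1-2^{-n})p_k(f)p_k(g)$ for $f,g\in A_n$.
\item[(b)] In $(A_n,*_n)$, the norm $p_k$ meets every requirement in
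$\mathcal R_n$.
\item[(c)] Each $D^n_{mi}$ has norm less than $C_m$ on $(A_n,p_k)$.
\item[(d)] $p_1\bigl(\det(D^n_{mi}u_{mj})_{i,j}\bigr)>1/C_m$, where the
determinant is computed with $*_n$.
\end{enumerate}
We start with $A_1=\C[\{1\}]$, any norm $p_1$, and $\mathcal R_1=\emptyset$.

Suppose that stage $n$ is complete, and write $l=l(n)$. Apply
Lemma~\ref{doubling} to $A_n$ and $n$. Put $A_{n+1}=A_n\oplus A_n\oplus J$, and
identify $a\in A_n$ with $(a,a,0)$. Then $\circ_0$ extends $*_n$. Take any norm
$|\cdot|$ on $J$, and for $k\le n$ define
\begin{equation}
\label{new norms}
 p_k(a,b,h)=\max\bigl\{p_k(a),\ p_{\max(k,l)}(b),\ |h|\bigr\}.
\end{equation}
These norms extend the old ones, and they decrease with $k$.

Conditions (a)--(d) of stage $n$ hold on $A_{n+1}$ for the product $\circ_0$
and the derivations $D^n_{mi}\oplus D^n_{mi}\oplus0$. Only (b) needs comment.
Let $(q,x,\rho,\epsilon,M)\in\mathcal R_n$, let $f=(a,b,h)$, and suppose that
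$p_k(f-q)\le\rho$. Then $p_k(a-q)\le\rho$ and $p_{\max(k,l)}(b-q)\le\rho$. Both
of these norms meet the requirement in $A_n$. If $a'$ and $b'$ are the
approximate quotients that they provide for $a$ and $b$, then $g=(a',b',0)$
satisfies $p_k(g)\le M$ and $p_k(f\circ_0g-x)<\epsilon$.

Now (b), (c) and (d) are finitely many strict inequalities. So for small
$\eta$ they remain true, for $k\le n$, $m<n$ and the requirements in
$\mathcal R_n$, if we take $*_{n+1}=\circ_\eta$ and
$D^{n+1}_{mi}=(D^n_{mi})_\eta$. Fix such an $\eta$, so small that also
\begin{align}
\label{product close}
 p_k(f*_{n+1}g-f\circ_0g)&\le2^{-n-1}p_k(f)p_k(g)
   &&(f,g\in A_{n+1},\ k\le n),\\
\label{derivation close}
 p_1(D^{n+1}_{mi}a-D^n_{mi}a)&\le2^{-n-1}p_1(a)
   &&(a\in A_n,\ i\le m<n).
\end{align}
Then (a) holds at stage $n+1$ for $k\le n$. Part (4) of the lemma provides the
derivations $D^{n+1}_{ni}$ and the elements $u_{nj}$. Choose $C_n$ so large
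that they satisfy (c) for $k\le n$, and (d).

Next we add new requirements. Choose a finite set
$Q_n\subset A_n\setminus\{0\}$ such that every $a\in A_n$ with $p_1(a)\le n$
is within $1/n$ of $Q_n$ in the norm $p_1$. We claim that there is an $M_n$
such that $p_1,\dots,p_n$ all meet, in $A_{n+1}$, the requirements
\begin{equation}
\label{new requirements}
 \bigl(q,\ x,\ \tfrac12p_l(q),\ 2p_l(x),\ M_n\bigr)\qquad(q,x\in Q_n).
\end{equation}
If $k>l$, then $g=0$ will do, since $p_k(x)\le p_l(x)$. If $k\le l$, and
$f=(a,b,h)$ satisfies $p_k(f-q)\le\frac12p_l(q)$, then
$p_l(b-q)\le\frac12p_l(q)$, and so $b\ne0$. By part (2) of the lemma there is a
$g$ with $f*_{n+1}g=(x,0,0)$. Hence
$$ p_k(f*_{n+1}g-x)=p_k(0,x,0)=p_l(x)<2p_l(x). $$
The same $g$ gives strict inequality in a neighborhood of $f$. By compactness
finitely many $g$ suffice, and the claim follows. Let $\mathcal R_{n+1}$
consist of $\mathcal R_n$ and the requirements \eqref{new requirements}.

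It remains to define $p_{n+1}$. Write $A_{n+1}=\C[\Sigma']$, and for
$0<\tau<1$ consider the norm
$$ p\Bigl(\sum\lambda_\gamma z^\gamma\Bigr)
   =\sum|\lambda_\gamma|\,\tau^{\gamma^2}. $$
It satisfies $p(fg)\le\tau^{2(\min\Sigma')^2}p(f)p(g)$, and $p(f)\to0$ as
$\tau\to0$, uniformly on bounded sets. The norm of $\partial_\phi$ with respect
to $p$ does not depend on $\tau$, so the norm of each special derivation tends
to $0$. Therefore, if $\tau$ is small, $p_{n+1}=p$ satisfies (a) and (c), meets
every requirement in $\mathcal R_{n+1}$ with $g=0$, and satisfies
\begin{equation}
\label{small}
 p_{n+1}\le2^{-n}p_n\quad\text{on $A_{n+1}$}.
\end{equation}
This completes the induction.

Let $R$ be the completion of $\bigcup_nA_n$ in the norm $\|\cdot\|=p_1$. By
\eqref{product close} and \eqref{derivation close}, the limits
$ab=\lim_n a*_nb$ and $D_{mi}a=\lim_nD^n_{mi}a$ exist for
$a,b\in\bigcup_nA_n$, and
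\begin{equation}
\label{limits}
 \|ab-a*_nb\|\le2^{-n}\|a\|\|b\|,\qquad
 \|D_{mi}a-D^n_{mi}a\|\le2^{-n}\|a\|
\end{equation}
whenever $a,b\in A_n$ and $m<n$. By (a) and (c) these maps extend to $R$, with
$\|ab\|\le\|a\|\|b\|$ and $\|D_{mi}\|\le C_m$. If $a_n,b_n\in A_n$ converge to
$a,b$, then \eqref{limits} gives $a_n*_nb_n\to ab$ and
$D^n_{mi}a_n\to D_{mi}a$. It follows that $R$ is a commutative Banach algebra,
that each $D_{mi}$ is a derivation, and, by (d), that
\begin{equation}
\label{det}
 \det(D_{mi}u_{mj})_{i,j}\ne0\qquad(m\ge1).
\end{equation}

Each $p_k$ extends to a seminorm on $R$ with $p_k\le\|\cdot\|$. By
\eqref{small}, $p_k(x)\to0$ as $k\to\infty$ for $x\in\bigcup_nA_n$, and hence
for all $x\in R$. We claim that each $p_k$ is a norm. By \eqref{new norms},
$(a,b,h)\mapsto a$ is a projection of $A_{n+1}$ onto $A_n$ that is contractive
for $p_1,\dots,p_n$. Composing these maps, we get projections $\pi_n:R\to A_n$
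with the same property, and so $\pi_na\to a$ for every $a\in R$. If $a\ne0$,
then $\pi_na\ne0$ for some $n\ge k$, and $p_k(a)\ge p_k(\pi_na)>0$.

Now we prove (1). Let $a,x\in R$ with $a\ne0$, and fix $l$. The distances from
$a$ and from $x$ to $Q_n$ tend to $0$. So there is an $n$ with $l(n)=l$, and
there are $q,x'\in Q_n$, such that
$$ \|a-q\|<\tfrac14p_l(a),\qquad\|x-x'\|<1/l. $$
Then $p_l(q)>\frac34p_l(a)$, and for all $m>n$ we have
$\|\pi_ma-q\|\le\|a-q\|<\frac12p_l(q)$. Since the requirements
\eqref{new requirements} belong to $\mathcal R_m$, there is a $g_m\in A_m$
with
$$ \|g_m\|\le M_n,\qquad\|(\pi_ma)*_mg_m-x'\|<2p_l(x'). $$
The bound $M_n$ does not depend on $m$. Hence by \eqref{limits},
$$ \|ag_m-(\pi_ma)*_mg_m\|\le M_n\|a-\pi_ma\|+2^{-m}M_n\|a\|\to0. $$
Thus $\dist(x,aR)\le2p_l(x')+1/l\le2p_l(x)+3/l$, and (1) follows on letting
$l\to\infty$.

Finally, let $F$ be a set with fewer than $m$ elements. By (1), $R$ has a field
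of fractions. Solving a homogeneous linear system there and clearing
denominators, we find $c_1,\dots,c_m\in R$, not all zero, such that
$\sum_ic_iD_{mi}$ vanishes on $F$. By \eqref{det}, this derivation does not
vanish at all of the $u_{mj}$. This proves (2).
\end{proof}

\section{Discontinuous Derivations}
\label{derivations}

For the rest of the paper, $R$ is any separable commutative Banach algebra with
the two properties of Theorem~\ref{algebra}. Our discontinuous maps will agree
with a continuous one on each finite set. We treat derivations first, as the
problem is then linear, but we set up the argument in a form that also applies
to automorphisms.

Let $\Der$ be the Banach space of bounded derivations of $R$. It is a module
over $R^\#$. For a finite set $F\subset R$, let $\Der_F$ be the closed
submodule of derivations that vanish on $F$. In subscripts we abbreviate
$F\cup\{u\}$ to $F,u$.

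Let us say that $u\in R$ is {\it free} over a finite set $F$ if $\xi u\ne0$ for
some $\xi\in\Der_F$. We say that $u$ is free over a countable set $S$ if it is
free over every finite subset of $S$.

\begin{lemma}
\label{free}
For every countable set $S\subset R$, some element of $R$ is free over $S$.
\end{lemma}

\begin{proof}
For each finite $F\subset S$ choose a nonzero $\xi_F\in\Der_F$. By Baire's
theorem, the kernels of the $\xi_F$ do not cover $R$.
\end{proof}

Let $\mathcal G$ be a topological group whose topology is given by a complete
metric. A family $(G_F)$ of closed subgroups of $\mathcal G$, indexed by the
finite subsets of $R$, will be called {\it admissible} if:
\begin{enumerate}
\item[(G1)] $G_{F'}\subset G_F$ whenever $F\subset F'$.
\item[(G2)] $G_{F,u}=G_F$ whenever $u$ is not free over $F$.
\item[(G3)] The product set $G_{F'}G_{F,u}$ is dense in $G_F$ whenever
$F\subset F'$ and $u$ is free over $F'$.
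\end{enumerate}
A {\it thread} over a set $S\subset R$ is a choice of a left coset $C_F$ of
$G_F$ for each finite $F\subset S$, such that $C_{F'}\subset C_F$ whenever
$F\subset F'$. The trivial thread is $C_F=G_F$.

We will use the abstract Mittag-Leffler theorem (see \cite{esterle-ml} or
\cite[Appendix A.1]{dales}). Suppose that $X_1,X_2,\dots$ are complete metric
spaces, and that $f_n:X_{n+1}\to X_n$ are continuous maps with dense range. The
theorem states that the first terms of those sequences $(x_n)\in\prod_nX_n$
with $f_n(x_{n+1})=x_n$ for all $n$ form a dense subset of $X_1$.

\begin{lemma}
\label{extension}
Let $(G_F)$ be admissible, let $(C_F)$ be a thread over a countable set $S$,
and let $u\in R$. Then $(C_F)$ extends to a thread over $S\cup\{u\}$. If $u$ is
free over $S$, then for a dense set of $g\in C_\emptyset$ there is an extension
with $C_{\{u\}}=gG_{\{u\}}$.
\end{lemma}

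\begin{proof}
Write $S$ as the union of finite sets
$\emptyset=F_1\subset F_2\subset\cdots$. It is enough to find $g_n$, for all
large $n$, such that
\begin{equation}
\label{coherent}
 g_n\in C_{F_n},\qquad g_n^{-1}g_{n+1}\in G_{F_n,u}.
\end{equation}
For then, if $F\subset S\cup\{u\}$ is finite, the coset $g_nG_F$ is eventually
independent of $n$, and it is $C_F$ when $F\subset S$. These cosets form the
required thread.

If $u$ is not free over $S$, then it is not free over $F_n$ for all large $n$.
By (G2), any choice of $g_n\in C_{F_n}$ then satisfies \eqref{coherent}.

So suppose that $u$ is free over $S$. Let $X_n$ be the set of
$(g_1,\dots,g_n)\in C_{F_1}\times\dots\times C_{F_n}$ such that
$g_i^{-1}g_{i+1}\in G_{F_i,u}$ for $i<n$. This is a closed subset of
$\mathcal G^n$. We claim that the map $X_{n+1}\to X_n$ which deletes the last
coordinate has dense range.

Let $(g_1,\dots,g_n)\in X_n$, and fix $c\in C_{F_{n+1}}$. Then
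$c^{-1}g_n\in G_{F_n}$. By (G3) there are $a_j\in G_{F_{n+1}}$ and
$k_j\in G_{F_n,u}$ with $a_jk_j\to c^{-1}g_n$. Thus $y_j=ca_jk_jg_n^{-1}$ tends
to the identity. Consider
$$ (y_jg_1,\dots,y_jg_n,\ ca_j). $$
The successive quotients of this list are $g_i^{-1}g_{i+1}$ for $i<n$, followed
by $k_j^{-1}$, so they lie in the correct subgroups. The last entry lies in
$C_{F_{n+1}}$. Since $C_{F_{i+1}}G_{F_i,u}\subset C_{F_i}$, downward induction
shows that the $i$th entry lies in $C_{F_i}$. So the list belongs to $X_{n+1}$,
and its first $n$ entries converge to $(g_1,\dots,g_n)$. This proves the claim.

By the Mittag-Leffler theorem, \eqref{coherent} can be solved for all $n\ge1$,
with $g_1$ anywhere in a dense subset of $X_1=C_\emptyset$. The resulting
thread has $C_{\{u\}}=g_1G_{\{u\}}$.
\end{proof}

Now we produce an admissible family. For a finite set $F$ and a nonzero
$w\in R$, put
\begin{equation}
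\label{EF}
 E_F=\overline{w\Der_F},
\end{equation}
the closure being taken in the operator norm. The essential point is that this
subspace of $\Der_F$ does not depend on $w$. Indeed, given $r\in R$, there are
$b_j\in R$ with $wb_j\to r$, and so $rD=\lim_jw(b_jD)$ belongs to
$\overline{w\Der_F}$ for every $D\in\Der_F$.

\begin{lemma}
\label{E admissible}
The family $(E_F)$ is admissible in the additive group $\Der$.
\end{lemma}

\begin{proof}
Condition (G1) is clear. If $u$ is not free over $F$, then
$\Der_{F,u}=\Der_F$, which gives (G2). For (G3), choose $\xi\in\Der_{F'}$ with
$w=\xi u\ne0$. If $D\in\Der_F$, then $wD-(Du)\xi\in\Der_{F,u}$, and so
$$ w^2D=w(Du)\xi+w\bigl(wD-(Du)\xi\bigr)\in E_{F'}+E_{F,u}. $$
Since $w^2\ne0$, the derivations $w^2D$ are dense in $E_F$.
\end{proof}

\begin{thm}
\label{derivation}
Assume CH, and let $S_0$ be a countable dense subset of $R$. Then $R$ has
$2^{\mathfrak c}$ derivations that vanish on $S_0$. In particular, $R$ and the
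integral domain $R^\#$ have discontinuous derivations.
\end{thm}

\begin{proof}
We use threads for the family $(E_F)$. A thread over $S$ determines a map
$\delta:S\to R$, by $\delta u=Du$ for any $D\in C_{\{u\}}$. On a finite set
$F\subset S$, this map agrees with every member of $C_F$. So if $S=R$, then
$\delta$ is a derivation.

Suppose that $S$ is countable and that $u$ is free over $S$. Choose
$\xi\in\Der$ with $w=\xi u\ne0$. Then $w\xi\in E_\emptyset$ and
$(w\xi)u=w^2\ne0$. Thus the continuous function $D\mapsto Du$ is not constant
on $C_\emptyset$, and hence not on any dense subset of it. By
Lemma~\ref{extension}, the thread has two extensions to $S\cup\{u\}$ whose maps
take different values at $u$.

Since $R$ is separable, CH allows us to write
$R=\{r_\alpha:\alpha<\omega_1\}$. By recursion, we attach a thread over a
countable set to every sequence of zeros and ones of countable ordinal length.
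The empty sequence gets the trivial thread over $S_0$. At limit ordinals we
take unions. Given the thread for a sequence of length $\alpha$, we choose a
free element $u$ by Lemma~\ref{free}, take two extensions that differ at $u$,
and extend each of them to $r_\alpha$ by Lemma~\ref{extension}. These are the
threads for the two successors of the sequence.

Each sequence of length $\omega_1$ now gives a thread over $R$, and so a
derivation that vanishes on $S_0$. Different sequences give different
derivations. As $S_0$ is dense, such a derivation is continuous only if it is
zero. Finally, we extend it to $R^\#$ by $\delta1=0$.
\end{proof}

\section{Uniqueness of the Norm}
\label{uniqueness}

A discontinuous derivation cannot simply be exponentiated. Instead we
exponentiate the spaces $E_F$, and repeat the argument in the resulting groups.

Let $\Aut R$ be the group of bounded automorphisms of $R$ with the norm
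topology, which is given by the complete metric
$\|g-h\|+\|g^{-1}-h^{-1}\|$. From now on $G_F$ denotes the closed subgroup
generated by $\{e^D:D\in E_F\}$. Its members fix each point of $F$. We need
three simple facts about these groups.

First, let $w\in R$ be nonzero. By \eqref{EF} and the continuity of the
exponential, finite products of automorphisms $e^{wD}$ with $D\in\Der_F$ are
dense in $G_F$.

Second, for $g\in\Aut R$ we have $g(wD)g^{-1}=g(w)\,gDg^{-1}$. Therefore
\begin{equation}
\label{conjugation}
 gE_Fg^{-1}=E_{g(F)},\qquad gG_Fg^{-1}=G_{g(F)}.
\end{equation}

Third, suppose that $t\mapsto Y_t\in E_F$ is piecewise continuous on a compact
interval $[0,m]$. Then the solution of the linear equation
$$ \dot a_t=Y_ta_t,\qquad a_0=I, $$
lies in $G_F$. Indeed, if $Y$ is a step function, then $a_t$ is a product of
exponentials. In general $a_t$ is invertible, and by Gronwall's inequality it
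is the norm limit of the solutions for step functions that converge uniformly
to $Y$.

\begin{lemma}
\label{G admissible}
The family $(G_F)$ is admissible in $\Aut R$.
\end{lemma}

\begin{proof}
Conditions (G1) and (G2) are inherited from $(E_F)$. For (G3), choose
$\xi\in\Der_{F'}$ with $w=\xi u\ne0$. By the first fact, applied to $w^2$, it
is enough to show that
$$ h=e^{w^2D^{(m)}}\cdots e^{w^2D^{(1)}}\in G_{F'}G_{F,u} $$
whenever $D^{(1)},\dots,D^{(m)}\in\Der_F$. Put $D_t=D^{(j)}$ for $j-1<t\le j$.
Then $h=h_m$, where $\dot h_t=w^2D_th_t$ and $h_0=I$. We will follow the path
$u_t=h_tu$ by automorphisms that fix $F'$.

We have $\dot u_t=w^2D_tu_t$, and so
$$ u_t=u+w^2s_t,\qquad s_t=\int_0^tD_\tau u_\tau\,d\tau. $$
Applying $\xi$, we obtain
$$ \xi u_t=wv_t,\qquad v_t=1+2s_t\,\xi(w)+w\,\xi(s_t)\in R^\#. $$
We have no control over the size of $v_t-1$. But it is quasi-nilpotent, so
$v_t$ is invertible for every $t$, and $v_t^{-1}$ is continuous in $t$. Put
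$$ Y_t=w\,v_t^{-1}(D_tu_t)\,\xi\in E_{F'}, $$
and let $a_t$ solve $\dot a_t=Y_ta_t$ with $a_0=I$. By the third fact,
$a_t\in G_{F'}$. Also
$$ Y_tu_t=w^2D_tu_t=\dot u_t. $$
Thus $u_t$ and $a_tu$ solve the same linear initial value problem, and so
$a_tu=u_t$.

Now consider $k_t=a_t^{-1}h_t$. It satisfies $k_0=I$ and
$$ \dot k_t=\bigl(a_t^{-1}(w^2D_t-Y_t)a_t\bigr)k_t. $$
Here $w^2D_t-Y_t=wZ_t$, where the derivation
$$ Z_t=wD_t-v_t^{-1}(D_tu_t)\,\xi $$
vanishes on $F$ and at $u_t$. Hence $wZ_t\in E_{F,u_t}$. Since $a_t^{-1}$ fixes
$F$ and sends $u_t$ to $u$, \eqref{conjugation} shows that
$a_t^{-1}(wZ_t)a_t\in E_{F,u}$. By the third fact again, $k_m\in G_{F,u}$, and
$h=a_mk_m$ is the desired factorization.
\end{proof}

\begin{thm}
\label{automorphism}
Assume CH, and let $S_0$ be a countable dense subset of $R$. Then $R$ has
$2^{\mathfrak c}$ automorphisms, each of which fixes every point of $S_0$, and
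agrees on every finite set with some bounded automorphism. All of these, other
than the identity, are discontinuous.
\end{thm}

\begin{proof}
We use threads for the family $(G_F)$. A thread over $S$ determines a map
$\theta:S\to R$, by $\theta u=gu$ for any $g\in C_{\{u\}}$. On a finite set
$F\subset S$ it agrees with every member of $C_F$. So $\theta$ is injective,
and if $S=R$ it is an algebra homomorphism.

Suppose that $S$ is countable and that $u$ is free over $S$. Choose
$\xi\in\Der$ with $w=\xi u\ne0$. The automorphisms $e^{tw\xi}$ lie in
$G_\emptyset$, and the derivative of $e^{tw\xi}u$ at $t=0$ is $w^2\ne0$. So
$g\mapsto gu$ is not constant on $C_\emptyset$. As before,
Lemma~\ref{extension} gives two extensions whose maps differ at $u$.

To obtain surjectivity, we observe that a thread can be inverted. If
$g\in C_F$, then by \eqref{conjugation},
$$ C_F^{-1}=G_Fg^{-1}=g^{-1}G_{\theta(F)}. $$
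Thus the sets $C_F^{-1}$ form a thread over $\theta(S)$, whose map is
$\theta^{-1}$. If $S$ is countable and $r\in R$, we can extend this inverse
thread to $\theta(S)\cup\{r\}$ and invert once more. The result is an extension
of the original thread, over a countable set, whose map has $r$ in its range.

Now run the recursion from the proof of Theorem~\ref{derivation}, with one
addition: at step $\alpha$ we put $r_\alpha$ into the range as well as into the
domain. Each sequence of length $\omega_1$ gives an automorphism of $R$ with
the stated properties, and different sequences give different automorphisms. A
continuous map that fixes the dense set $S_0$ is the identity.
\end{proof}

\begin{cor}
\label{norms}
Assume CH. Then there is a commutative unital integral domain that carries
$2^{\mathfrak c}$ pairwise inequivalent norms, each of which makes it a
separable Banach algebra. These norms coincide on a subalgebra that is dense
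for all of them, and any two of them are equivalent on every finitely generated
subalgebra.
\end{cor}

\begin{proof}
Extend each automorphism $\theta$ of Theorem~\ref{automorphism} to $R^\#$ by
$\theta1=1$, and put $\|a\|_\theta=\|\theta a\|$. Then $\theta$ is an isometric
isomorphism of $(R^\#,\|\cdot\|_\theta)$ onto $(R^\#,\|\cdot\|)$. It fixes each
point of the unital algebra generated by $S_0$, so this algebra is dense for
$\|\cdot\|_\theta$, and all the norms coincide there. If $\|\cdot\|_\theta$ and
$\|\cdot\|_{\theta'}$ are equivalent, then $\theta'\theta^{-1}$ is continuous.
Since it fixes a dense set, $\theta=\theta'$. Finally, on a finitely generated
subalgebra $\theta$ agrees with a bounded automorphism, so there
$\|\cdot\|_\theta$ is equivalent to $\|\cdot\|$.
\end{proof}

\begin{cor}
\label{questions}
Under CH the answers to {\rm(Q1)}, {\rm(Q2)} and both parts of {\rm(Q3)} are
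negative, even for separable commutative Banach algebras without zero
divisors. If ZFC is consistent, then it does not prove a positive answer to any
of them.
\end{cor}

\begin{proof}
An algebra without zero divisors is semiprime. So Corollary~\ref{norms} answers
(Q1), and Theorem~\ref{derivation} answers (Q2). The separating ideal of a
discontinuous derivation or automorphism of $R$ is a nonzero closed ideal.
Hence it is all of $R$, which contains no nonzero nilpotent element. This
answers (Q3). The last statement follows from G\"odel's theorem that CH is
consistent with ZFC, if ZFC itself is consistent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{allan} G. R. Allan, Embedding the algebra of formal power series in a
Banach algebra, {\it Proc. London Math. Soc.} (3) {\bf 25} (1972), 329--340.

\bibitem{cusack} J. Cusack, Automatic continuity and topologically simple
radical Banach algebras, {\it J. London Math. Soc.} (2) {\bf 16} (1977),
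493--500.

\bibitem{dales-hom} H. G. Dales, A discontinuous homomorphism from $C(X)$,
{\it Amer. J. Math.} {\bf 101} (1979), 647--734.

\bibitem{dales} H. G. Dales, {\it Banach algebras and automatic continuity},
London Math. Soc. Monographs 24, Clarendon Press, Oxford, 2000.

\bibitem{dales-woodin} H. G. Dales and W. H. Woodin, {\it An introduction to
independence for analysts}, Cambridge University Press, 1987.

\bibitem{enflo} P. Enflo, On the invariant subspace problem for Banach spaces,
{\it Acta Math.} {\bf 158} (1987), 213--313.

\bibitem{esterle-hom} J. Esterle, Injection de semi-groupes divisibles dans des
alg\`ebres de convolution et construction d'homomorphismes discontinus de
$C(K)$, {\it Proc. London Math. Soc.} (3) {\bf 36} (1978), 59--85.

\bibitem{esterle} J. Esterle, Quasimultipliers, representations of $H^\infty$,
and the closed ideal problem for commutative Banach algebras, in {\it Radical
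Banach algebras and automatic continuity}, Lecture Notes in Math. 975,
Springer, 1983, 66--162.

\bibitem{esterle-ml} J. Esterle, Mittag-Leffler methods in the theory of Banach
algebras and a new approach to Michael's problem, {\it Contemp. Math.}
{\bf 32} (1984), 107--129.

\bibitem{garimella1} R. V. Garimella, Continuity of derivations on some
semiprime Banach algebras, {\it Proc. Amer. Math. Soc.} {\bf 99} (1987),
289--292.

\bibitem{garimella2} R. Garimella, Non-maximal closed prime ideals in a unital
commutative Banach algebra are accessible, preprint, 2025, arXiv:2505.04849.

\bibitem{johnson} B. E. Johnson, The uniqueness of the (complete) norm
topology, {\it Bull. Amer. Math. Soc.} {\bf 73} (1967), 537--539.

\bibitem{johnson-sinclair} B. E. Johnson and A. M. Sinclair, Continuity of
derivations and a problem of Kaplansky, {\it Amer. J. Math.} {\bf 90} (1968),
1067--1073.

\bibitem{kmot} N. Kalton, S. Montgomery-Smith, K. Oleszkiewicz and Y. Tomilov,
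Power-bounded operators and related norm estimates, {\it J. London Math. Soc.}
(2) {\bf 70} (2004), 463--478; arXiv:math/0211254.

\bibitem{loy} R. J. Loy, Uniqueness of the complete norm topology and
continuity of derivations on Banach algebras, {\it T\^ohoku Math. J.} {\bf 22}
(1970), 371--378.

\bibitem{moser} J. Moser, On the volume elements on a manifold, {\it Trans.
Amer. Math. Soc.} {\bf 120} (1965), 286--294.

\bibitem{openai} OpenAI, Backward intertwiners and a transitive commutant,
preprint, 2026, github.com/openai/math.

\bibitem{phillips-weaver} N. C. Phillips and N. Weaver, The Calkin algebra has
outer automorphisms, {\it Duke Math. J.} {\bf 139} (2007), 185--202.

\bibitem{read1} C. J. Read, Quasinilpotent operators and the invariant subspace
problem, {\it J. London Math. Soc.} (2) {\bf 56} (1997), 595--606.

\bibitem{read2} C. J. Read, Normed ``upper interval'' algebras without
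nontrivial closed subalgebras, {\it Studia Math.} {\bf 171} (2005), 295--303.

\bibitem{runde} V. Runde, Automatic continuity of derivations and epimorphisms,
{\it Pacific J. Math.} {\bf 147} (1991), 365--374.

\bibitem{thomas} M. P. Thomas, The image of a derivation is contained in the
radical, {\it Ann. of Math.} (2) {\bf 128} (1988), 435--460.

\bibitem{quasidiagonal} {\it Quasinilpotent and quasidiagonal operators without
invariant subspaces on real and complex Hilbert spaces}, preprint, 2026,
arXiv:2612.11974.

\bibitem{factors} {\it Quasinilpotent generators without nontrivial invariant
projections in hyperfinite factors of types $II_\infty$ and $III$}, preprint,
2026, arXiv:2612.12238.

\bibitem{convex} {\it Invariant convex sets for operators without non-trivial
invariant subspaces}, preprint, 2026, arXiv:2612.15738.

\end{thebibliography}

\end{document}
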